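\documentclass[11pt,a4paper]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,dsfont,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\def\P{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\id}{\mathds{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Block}{\textup{Block}}
\newcommand{\Link}{\textup{Link}}
\newcommand{\Piv}{\textup{Piv}}
\newcommand{\Good}{\textup{Good}}
\newcommand{\Sep}{\textup{Sep}}
\newcommand{\Fail}{\textup{Fail}}
\newcommand{\Low}{\textup{Low}}

\begin{document}

\title[A universal scaling limit for strongly correlated percolation]{Strongly correlated Gaussian percolation with separated scales: a universal scaling limit in every dimension}
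\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study critical level-set percolation for a class of Gaussian fields in dimension $d\ge2$ whose covariance is of order $|x|^{-\alpha}$. The long-range part of the field is a Weierstrass-type sum over the scales $b^k$. We prove that, if $b$ is large and $\alpha$ is small, the critical and near-critical crossing probabilities converge to a non-degenerate scaling limit. The limit is universal: it is the same in the continuum and on a wide class of periodic lattices, and does not depend on the short-range part of the field. It is invariant under all isometries, and scales with the Weinrib--Halperin exponent $\nu=2/\alpha$.

The main case is $d\ge3$, where there is no duality or exact solvability, and the critical level is unknown. The proof rests on a ratio limit theorem for pivotal points with a polynomial rate that is uniform in $\alpha$.
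\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be a centred Gaussian field on $\R^d$, $d\ge2$, or on a periodic graph drawn in $\R^d$, with covariance of order $|x|^{-\alpha}$. Let $\ell_c$ be the infimum of the levels $\ell$ at which $\{f\le\ell\}$ has an unbounded component. We are interested in the large-scale connectivity of $\{f\le\ell\}$ at and near $\ell_c$.

For small $\alpha$, physicists predict that the transition is governed by the long-range correlations. The correlation length exponent should be $\nu=2/\alpha$, and microscopic details should be irrelevant \cite{w84,cdpr}. In the formulation of \cite{lps}, universality asks that critical crossing probabilities have a scaling limit which does not remember the lattice.

Away from $\ell_c$, a form of this universality is known. Muirhead and Severo \cite{ms} showed that for $\alpha\le1$ subcritical connection probabilities are governed by the asymptotics of the covariance, and deduced that $\nu\ge2/\alpha$ in the plane. See \cite{m24} for subcritical sharpness and \cite{cmn} for supercritical disconnection.

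At $\ell_c$, scaling limits are mainly a planar subject \cite{smi,gps18}. For Bernoulli percolation on $\Z^3$, quasi-multiplicativity has recently been obtained \cite{glz}, but as far as we know the convergence of crossing probabilities is open. The closest work to ours concerns the Gaussian free field on the metric graph of $\Z^d$. Its exponents were computed in \cite{dpr}, and Cai and Ding \cite{cd} have constructed a conformally invariant scaling limit of its critical clusters for $d\in\{3,4,5\}$. That model has an exact structure: $\ell_c=0$, and the critical clusters are those of a loop soup. Both features are lost when the model is perturbed.

In this paper we prove existence and universality of the near-critical scaling limit, in every dimension, for a class of strongly correlated models with no such structure. Two ideas guide us.
\begin{itemize}
\item By the Cameron--Martin theorem, a crossing at scale $R$ has only about $R^{\alpha/2}$ pivotal points. Distinct clusters therefore rarely come close, which gives a separation of arms without planarity.
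\item If the neighbourhood of a pivotal point forgets the macroscopic geometry at rate $R^{-c}$, then any microscopic change of the model acts as a change of level, up to a relative error $R^{-c}$. The absolute error vanishes when $\alpha$ is small compared with $c$.
\end{itemize}

We end with some notation. We write $|\cdot|$ for the sup-norm, $B_r(x)$ for the closed box of radius $r$ about $x$, $B_r=B_r(0)$, and $S^r=S+B_r$. The \emph{cell} of $y\in\Z^d$ is $y+[0,1)^d$. We set $[h]_S=\sup_S(\|\nabla h\|_1+\|\nabla^2h\|_1)$, omitting $S$ when it is the region under consideration.

\subsection{A first description of the results}
Fix a smooth isotropic $q\ge0$, supported in $B_{1/2}$, with $\int q^2=1$ and
\begin{equation}\label{e:q}
\hat q(u)\asymp e^{-\sqrt{\|u\|_2}},\qquad u\in\R^d.
\end{equation}
Such a kernel is constructed in Section \ref{s:prelim}. Let $W_0,W_1,\dots$ be independent white noises and $\phi_k=q\star W_k$. For an even integer $b$ and $\alpha>0$, define
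\[
\psi(x)=\sum_{k\ge1}\sigma^k\phi_k(x/b^k),\qquad \sigma=b^{-\alpha/2}.
\]
This is a smooth, isotropic, positively correlated Gaussian field with covariance $\asymp(1+|x|)^{-\alpha}$. We first consider two models:
\begin{itemize}
\item the smooth field $f=\phi_0+\psi$ on $\R^d$;
\item the field $f=\xi+\psi$ on $\Z^d$ with $\xi$ i.i.d.\ standard Gaussian, that is, Bernoulli site percolation in the correlated environment $\psi$.
\end{itemize}

A \emph{quad} is a triple $\cQ=(A,A',D)$ of non-empty compact sets with $A,A'\subset D$ disjoint. It is \emph{proper} if some component of the interior of $D$ meets the interiors of both $A$ and $A'$. Let $\cQ^\eps=(A^\eps,A'^\eps,D^\eps)$. For $\lambda\in\R$ define
\[
P_n(\cQ,\lambda)=\P\big[\{f\le\ell_c+\lambda b^{-n\alpha/2}\}\cap b^nD\text{ contains a path from $b^nA$ to $b^nA'$}\big],
\]
where $\ell_c$ is the critical level of the model in question.

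\begin{theorem}[Existence and universality of the scaling limit]\label{t:spec}
Let $d\ge2$. For every large enough even $b$ there is $\alpha_0>0$ such that the following holds for $\alpha\in(0,\alpha_0)$. In both models $\ell_c$ is finite and $\{f\le\ell_c\}$ does not percolate. There is a function $\Pi$, the same for both models, such that for all $\cQ$ and $\lambda$
\begin{equation}\label{e:main}
\lim_{\eps\downarrow0}\liminf_{n\to\infty}P_n(\cQ^\eps,\lambda)=\lim_{\eps\downarrow0}\limsup_{n\to\infty}P_n(\cQ^\eps,\lambda)=\Pi(\cQ,\lambda).
\end{equation}
Moreover:
\begin{enumerate}
\item $\Pi(\cdot,\lambda)$ is invariant under all Euclidean isometries.
\item $\Pi(b\cQ,\lambda)=\Pi(\cQ,b^{\alpha/2}\lambda)$.
\item If $\cQ$ is proper, then $\Pi(\cQ,\lambda)\in(0,1)$, and it tends to $0$ as $\lambda\to-\infty$ and to $1$ as $\lambda\to\infty$.
\end{enumerate}
\end{theorem}

As for distribution functions, \eqref{e:main} expresses convergence at continuity points. By monotonicity it gives $P_n(\cQ^\eps,\lambda)\to\Pi(\cQ^\eps,\lambda)$ for all but countably many small $\eps>0$.

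\subsection{Discussion and open questions}

\subsubsection{Emergent symmetry and the exponent $\nu$}
For the lattice model, (1) says that rotation invariance appears in the limit. By (3), the critical window at scale $R$ has width of order exactly $R^{-\alpha/2}$, on both sides of $\ell_c$. This is the prediction $\nu=2/\alpha$.

\subsubsection{What is not proved}
Our result falls short of the full prediction in two ways. First, $\alpha$ must be small, and $\alpha_0$ is not explicit. Second, the scales must be separated. The covariance of $\psi$ is $\|x\|_2^{-\alpha}$ times a log-periodic function, so it is not regularly varying as in \cite{ms}. Accordingly the limit is taken along the scales $b^n$, and may depend on $b$ and $q$. The separation is essential to our proof of the a priori bounds in Section \ref{s:apriori}.

\begin{question}
Does Theorem \ref{t:spec} hold in $d\ge3$ for the covariance $(1+\|x\|_2^2)^{-\alpha/2}$ with small $\alpha$? Is the limit then M\"obius invariant?
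\end{question}

\subsection{The general result}

\begin{definition}\label{d:adm}
A \emph{$\Lambda$-admissible model} is a field $f=\xi+\psi$ on a space $\Gamma$, with $\E\sup_{\Gamma\cap B_1}|\xi|\le\Lambda$, of one of the following kinds.
\begin{itemize}
\item $\Gamma$ is a $\Z^d$-periodic graph in $\R^d$, with between $1$ and $b^d$ vertices per cell and edges of length at most $1$, whose vertices in $B_1$ are connected inside $B_2$. Further $\xi(z)=\int p_z\,dW_0$, where $(p_z)$ is a periodic family of non-negative functions with $p_z$ supported in $B_1(z)$.
\item $\Gamma=\R^d$ and $\xi=p\star W_0$, where $p\ge0$ is smooth, supported in $B_1$, and satisfies $\|p\|_{C^3}\le\Lambda$ and $\|p\|_{L^2}\ge1/\Lambda$.
\end{itemize}
\end{definition}

No rotation or reflection symmetry is assumed.

\begin{theorem}\label{t:gen}
Fix $d\ge2$, $q$ and $\Lambda$. For every large enough even $b$ there are $\alpha_0,\eta>0$ such that, for $\alpha\in(0,\alpha_0)$, the conclusions of Theorem \ref{t:spec} hold for all $\Lambda$-admissible models with the same $\Pi$. Moreover, let $\eps_n=b^{-\eta n}$. For any two such models there is $C$ such that
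\begin{equation}\label{e:comp}
P_n(\cQ,\lambda)\le P_n'(\cQ^{\eps_n},\lambda)+C\eps_n
\end{equation}
whenever $|\lambda|\le\sigma^{-n}$, $D\subset B_{1/2}$ and $\operatorname{dist}(A,A')\ge3\eps_n$.
\end{theorem}

We always take $\Lambda$ large enough that the two models above are admissible, so that Theorem \ref{t:spec} is a special case.

\subsection{Sketch of the proof}
We first show that the field truncated at scale $b^k$ passes from having no long paths to having a unique local giant within a window of width $M\sigma^k$, with $M$ independent of $k$ and $\alpha$. Each new scale widens the window by a constant. This loss is recovered by gluing clusters in the rare deep wells of $\phi_k$, which play the role of the seeds in \cite{gm}. The key fact is that a long cluster cannot avoid such wells.

Next we consider two independent configurations, each with a pivotal point. At most scales the two arms of a pivotal point are well separated. A Cameron--Martin shift then routes both arms through a standard neck, inside which the two configurations have the same law. This happens with positive probability at each scale, and yields a ratio limit theorem. The scheme follows the planar arguments of Kesten \cite{k86,k87} and Garban, Pete and Schramm \cite{gps13}. Forcing a local picture at one of many scales by a Cameron--Martin shift is also central to \cite{gwm}.

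Finally we interpolate between two models and compensate by moving the level, as in \cite{ag,dgrs}. Those works compare the two derivatives up to constants, whereas we show that they are proportional up to a vanishing error. Applied to a model and its own rescaling, this gives convergence.

\subsection{Outline of the rest of the paper}
Section \ref{s:prelim} collects preliminaries, and Section \ref{s:apriori} proves the a priori bounds. Section \ref{s:piv} counts pivotal boxes, and Section \ref{s:renewal} constructs the coupling at one scale. Section \ref{s:ratio} proves the ratio limit theorem, and Section \ref{s:final} deduces Theorem \ref{t:gen}.

\section{Preliminaries}\label{s:prelim}

\subsection{Mixed models and generations}
The \emph{reference model} is $\Gamma=\Z^d$, $\xi=0$. Given an admissible model, take its disjoint union with the reference model, using the same $\psi$, and join by an edge any two points of different parts at distance at most $1$. Independently retain each closed unit cube of the first part with probability $s$, and each vertex of the second with probability $s'$, where $\max(s,s')=1$. Set $\xi=+\infty$ at points that are not retained. We call this a \emph{mixed model}. The cases $s'=0$ and $s=0$ are the two original models. Until Section \ref{s:final} we fix a mixed model.

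The \emph{noise of generation} $k\ge1$ is $W_k$. Generation $0$ consists of $W_0$ and the retention variables. \emph{Working in generation $k$} means dividing lengths by $b^k$ and heights by $\sigma^k$. In these units, let $F_k$ be the sum of the generations below $k$, and let $G_k=F_k+\phi_k$. Thus
\[
F_1(x)=\sigma^{-1}\xi(bx),\qquad F_{k+1}(x)=\sigma^{-1}G_k(bx).
\]
Both $F_k$ and $G_k$ are $\Z^d$-stationary, and their value at a point depends on the noise within distance $1/2$.

A point is \emph{open} for a field $v$ if $v\le0$ there. An event is \emph{decreasing} if it is preserved when the field is lowered. All kernels are non-negative, so decreasing events are positively correlated \cite{pitt}, also after conditioning on the noise in a given region. We call this the FKG inequality.

Unless indicated, constants do not depend on $\alpha$, on $k$ or on the mixed model. Constants $C_b$ may depend on $b$, and $o(1)$ refers to $b\to\infty$. We always have $\sigma\ge1/2$. We write $\bar q=q/\int q$.

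\subsection{Shifts of the noise}
If a white noise $W$ is replaced by $W-ta$, the probability of an event $E$ has derivative
\[
\partial_a\P[E]=\E[\langle a,W\rangle\id_{E^c}]
\]
at $t=0$. This is linear in $a$ and at most $\|a\|_{L^2}$. If $E$ is decreasing, it is monotone in the function by which the field is lowered, even for shifts of different generations. The next lemma is a variant of an estimate in \cite{dm}.

\begin{lemma}\label{l:inf}
Let $E$ be a decreasing event of $\phi=q\star W$, and let $\mathcal F$ be generated by the noise outside $B_r(y)$. Then
\[
\E\min\{\P[E|\mathcal F],\P[E^c|\mathcal F]\}\le C\,\partial_{\id_{B_{r+1}(y)}}\P[E].
\]
\end{lemma}
\begin{proof}
A shift of norm $t$ supported in $B_r(y)$ changes $\phi$ by at most $t\beta$, where $\beta=\bar q\star\id_{B_{r+1}(y)}$. By the Gaussian isoperimetric inequality,
$\P[\phi-t\beta\in E|\mathcal F]\ge\Phi(\Phi^{-1}(\P[E|\mathcal F])+t)$, with $\Phi$ the normal distribution function. Let $t\downarrow0$, using Fatou's lemma and $\Phi'(\Phi^{-1}(p))\ge c\min(p,1-p)$.
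\end{proof}

Condition \eqref{e:q} lets one generation cancel all coarser ones. Define $p_j$ by $\hat p_j(u)=\hat q(u)/\hat q(u/b^j)$, for $j\ge1$. By \eqref{e:q}, each Sobolev norm of $p_j$ is bounded uniformly in $j$ and $b$. For $g\in L^2$ or $g$ a white noise,
\begin{equation}\label{e:rep}
(q\star g)(\cdot/b^j)=q\star\big[(p_j\star g)(\cdot/b^j)\big].
\end{equation}

To construct $q$, let $\chi$ be the autoconvolution of a non-negative isotropic Gevrey bump with small support, chosen so that $0\le\hat\chi(u)\le Ce^{-\|u\|_2^{3/4}}$. Multiply $\chi$ by the isotropic stable density with Fourier transform $e^{-\sqrt{\|u\|_2}}$, and normalise. Then \eqref{e:q} follows from the subadditivity of the square root.

\subsection{Peierls estimates}
Sites of $\Z^d$ are adjacent here if they are at sup-distance $1$.

\begin{lemma}\label{l:peierls}
There is $\delta_0\in(0,1/2)$ with the following property. Consider a $20$-dependent site percolation in which each site is good with probability at least $1-\delta_0$, and let $r\le R$. With probability at least $1-CR^de^{-cr}$, some connected set of good sites in $B_{R+r}$ meets every connected subset of $B_R$ of diameter at least $r$. Moreover, each site is in an infinite good cluster with probability at least $1/2$.
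\end{lemma}
\begin{proof}
Declare the sites outside $B_{R+r}$ good. By path counting, with the stated probability all bad clusters have diameter less than $r/10$. The outer boundary of a bad cluster is good, and it is connected \cite{timar}. So the sites of $B_R$ that are neither in nor surrounded by a bad cluster lie in one good component, and every connected set of diameter $r$ contains such a site. The last statement follows by summing over the size of a surrounding bad cluster.
\end{proof}

We use the following events, with $x=0$ if it is omitted.
\begin{itemize}
\item $\Block_r(x)$: no open path joins $B_r(x)$ to $B_{2r}(x)^c$.
\item $\Link_r(x)$: some open component of $B_{6r}(x)$ meets $B_r(x)$ and $B_{5r}(x)^c$, and contains every point of $B_{2r}(x)$ that is connected to $B_{4r}(x)^c$.
\end{itemize}
We call this component the \emph{local giant}. If $\Link_r$ holds at two points within distance $r$, their local giants intersect. So Lemma \ref{l:peierls} has the following consequence, for a field that depends on the noise within distance $r$.
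\begin{itemize}
\item[(P)] If $\Block_r$ has probability at least $1-\delta_0$ at each point of $r\Z^d\cap B_{11R/2}$, then $\Block_R$ fails with probability at most $Ce^{-cR/r}$. The same holds for $\Link$.
\end{itemize}

\section{A priori bounds: the critical window at every scale}\label{s:apriori}

Let $N(x)$ be the number of open components of $B_3(x)$ that meet both $B_1(x)$ and $B_2(x)^c$. The main result of this section is the following.

\begin{proposition}\label{p:window}
There is $M=M(d,q,\Lambda)\ge2$ such that the following holds if $b$ is large and $\sigma\ge1-1/M$. There are numbers $m_k$, with $|m_1|\le M$ and $|\sigma m_{k+1}-m_k|\le2M$, such that for every $k\ge1$ and every deterministic $h$ with $[h]_{B_6}\le\sqrt b$, each of the following has probability at least $1-e^{-\sqrt b}$:
\begin{enumerate}
\item[(a)] $\Block_1$ holds for $F_k-m_k$;
\item[(b)] $\Link_1$ holds for $F_k+h$, provided that $h\le-m_k-M$ on $B_6$;
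\item[(c)] $N(0)\le b^{3d}$ for $F_k+h$.
\end{enumerate}
\end{proposition}

When $k$ is clear we write $F,G,\phi,m$. Since $[\phi]_{B_{10b}}\le\sqrt b/2$ except with probability $Cb^de^{-cb}$, we may apply (b) and (c) to $\phi+h$, conditionally on $\phi$, whenever $[h]\le\sqrt b/2$. We set $\rho=\lceil\log^2b\rceil$.

\subsection{Long clusters cannot avoid wells}
The next proof bounds a total influence by the length of an exploration, as in \cite{os}.

\begin{lemma}\label{l:capture}
Fix $p,\kappa>0$ and let $b$ be large. Assume (c) in generation $k$, and let $b^\kappa\le L\le b$ and $[h]\le\sqrt b/2$. Let $\mathcal U\subset\Z^d$, and for $y\in\mathcal U$ let $E_y$ be a decreasing event of $\phi|_{B_\rho(y)}$ with $\P[E_y]\ge p$. Then for each $x\in\Z^d$ the following holds for $F+\phi+h$ with probability at least $1-b^{-2d}$. Every open component of $B_L(x)$ that meets $B_1(x)$ and $B_{L-1}(x)^c$
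\begin{itemize}
\item meets the cell of some $y\in\mathcal U$ for which $E_y$ occurs, or
\item contains a path of diameter at least $\rho$ that avoids the cells of $\mathcal U$.
\end{itemize}
\end{lemma}
\begin{proof}
Condition on $F$ and on the noise in $B_4(x)$. We may assume $N(x)\le b^{3d}$. Choose a point $z$ in one of these $N(x)$ components. Let $\mathcal C$ be the set of cells met by the component of $z$ in $B_L(x)$, and let $E$ be the decreasing event that this component satisfies one of the two alternatives. It suffices to show that
\begin{equation}\label{e:cap}
\P[E^c,\ |\mathcal C|\ge L/2]\le b^{-6d}.
\end{equation}

Explore the component by finding the cells of $\mathcal C$ one at a time. Each time, reveal $W_k$ in all cells within distance $2\rho$ of the cell found. This determines $E$. Let $n\ge\sqrt L$, and condition on the exploration until $n$ cells have been found. Call $y\in\mathcal U$ \emph{far} if it is at distance more than $4\rho$ from these, and let $H$ be the number of far cells in $\mathcal C$. On $E^c$, each cell of $\mathcal C$ is within $\rho+2$ of a cell of $\mathcal C\cap\mathcal U$. So on $E^c$ both $|\mathcal C|$ and the number $\tau$ of cells still to be revealed are at most $C\rho^d(H+n)$.

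For far $y$, the event $E\cup\{y\in\mathcal C\}$ is decreasing, and its intersection with $E_y$ lies in $E$. Given the noise outside $B_{\rho+1}(y)$, the FKG inequality therefore bounds $p\,\P[y\in\mathcal C,E^c]$ by $\min\{\P[E],\P[E^c]\}$. Apply Lemma \ref{l:inf} and sum over $y$. Since each cell contributes non-negatively to the derivative,
\[
p\,\E[H\id_{E^c}]\le C\rho^d\,\E[S_\tau\id_{E^c}],
\]
where $S_t$ is the total mass of $W_k$ in the next $t$ revealed cells. (Cells that are never revealed contribute zero.) Now $S$ is a standard Gaussian random walk, so $\E\sup_t(S_t-t/\sqrt n)\le\sqrt n$. Hence
\[
p\,\E[H\id_{E^c}]\le C\rho^{2d}\big(n^{-1/2}\,\E[H\id_{E^c}]+\sqrt n\big),
\]
and so $\E[H\id_{E^c}]\le n^{2/3}$ for large $b$. On $E^c$, $|\mathcal C|\ge\rho^{2d}n$ forces $H\ge n$. Thus the conditional probability of $E^c\cap\{|\mathcal C|\ge\rho^{2d}n\}$ is at most $n^{-1/3}\le b^{-\kappa/6}$. Between $\sqrt L$ and $L/2$ this can be iterated a number of times that diverges with $b$, which proves \eqref{e:cap}.
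\end{proof}

\subsection{Paths of a prescribed shape}
We use the influence theorem of \cite{bkkkl} on a torus, as in \cite{br}. It states that for an event of probability $P$ in a product of $n$ identical probability spaces, there is a coordinate such that, with probability at least $cP(1-P)(\log n)/n$, the other coordinates do not determine the event.

\begin{lemma}\label{l:conn}
Fix $C_0,\delta>0$ and a large integer $K$, and let $b$ be large. Assume (a) and (b) in generation $k$. Suppose that $|\ell-m|\le C_0$, and that $\Block_{Kb}$ fails for $G-\ell$ with probability at least $\delta$. Then there are points $y_0=0,y_1,\dots,y_J\in\Z^d\cap B_K$ at mutual distances at least $20$, with $J=\lfloor K/30\rfloor$, such that with probability at least $1-b^{-c}$ some component of $\{G\le\ell+1\}\cap B_{2Kb}$ meets every $B_b(by_i)$. Here $c=c(C_0,\delta,K,M)>0$.
\end{lemma}
\begin{proof}
Make the noise periodic with period $10Kb$. Let $E$ be the event that $\{G\le t\}$ contains a path of diameter at least $Kb$, and let $P(t)$ be its probability, for $t\in[\ell,\ell+1]$. Then $P(\ell)\ge\delta$. Let $E^+$ (resp.\ $E^-$) be the event that $E$ holds after opening (resp.\ closing) all periodic copies of $B_2(y)$. Outside $E^+\setminus E^-$, the noise in the cell of $y$ is irrelevant.

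Let $C_1=C_0+M+1$. Apart from an event of probability $Ce^{-\sqrt b}$, the following two statements hold.
\begin{itemize}
\item If $\phi\le-C_1$ on $B_{20}(y)$, then $E^+$ implies $E$. Indeed $\Link_1$ holds on $\Z^d\cap B_{10}(y)$ by (b). A path can be rerouted through the local giants, and an endpoint in $B_7(y)$ can be replaced by a point of these giants lying further in the required coordinate direction.
\item If $\phi\ge C_1$ on $B_{20}(y)$, then $E$ implies $E^-$, since by (a) no long path meets $B_2(y)$.
\end{itemize}
Both conditions on $\phi$ have probability at least $c$. Condition on $F$ and on the noise outside $B_{21}(y)$. By the FKG inequality and Lemma \ref{l:inf},
\[
\P[E^+\setminus E^-]\le C\,\partial_{\id_{B_{22}(y)}}\P[E]+Ce^{-\sqrt b}.
\]
Sum over $y$. By symmetry and the influence theorem, $P'\ge cP(1-P)\log b-b^{-1}$. Hence $P(\ell+1)\ge1-b^{-c}$.

On a path realising $E$, mark the first points at distance at least $25ib$ from its start, for $i\le J$, and round them to $b\Z^d$. On the torus the number of possible outcomes depends only on $K$. By the FKG inequality (the square-root trick), one outcome is realised with probability at least $1-b^{-c'}$. Translate it so that $y_0=0$. The resulting event has the same probability in $\R^d$.
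\end{proof}

\subsection{Proof of Proposition \ref{p:window}}
\emph{The first generation.} We use the original units. Choose $\Lambda'$ with $\P[\sup_{B_{20}}|\xi|>\Lambda']\le\delta_0$, the supremum being over retained points. Set $m_1=-2\Lambda'-1$ and $M_*=4\Lambda'+1$. Since one part of the model is fully retained, $\Link_3$ holds when all retained points of $B_{20}$ are open. So (P) gives (a), and (b) with $M_*$ in place of $M$.

For (c), note that a closed unit cube of a discrete part has at most $Cb^d$ open components. In the continuum, the number of components is at most the number of critical points of the field restricted to the faces of the cube, of all dimensions. This has bounded mean by the Kac--Rice formula. Call $x$ good if the unit cubes in $B_2(x)$ carry at most $Cb^d$ components in total. For large $C$, Lemma \ref{l:peierls} shows that, except with probability $Ce^{-cb}$, every path from $B_b$ to $B_{2b}^c$ meets $B_1(x)$ for a good $x$. Then $N(0)\le Cb^{2d}$.

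\smallskip
\emph{Constants.} Choose $A_0$ with $\P[\sup_{B_6}|\phi|>A_0]\le\delta_0/2$. Let $\Low(y)=\{\phi\le-A_0-1\text{ on }B_6(y)\}$, and let $p>0$ be its probability. Take $K$ large, with $(3K)^d(1-p)^{\lfloor K/30\rfloor}\le\delta_0/2$. Choose $A_1\ge A_0+M_*$ with $\P[\sup_{B_{4K}}|\phi|>A_1]\le\delta_0/2$. Set $M=2A_1+3$, and then take $b$ large. Assume the proposition up to generation $k$, and work in generation $k$.

\smallskip
\emph{Proof of (a).} For $G-(m-A_0)$, the event $\Block_1$ has probability at least $1-\delta_0$. So does $\Link_1$ for $G-(m+M+A_0)$. By (P) and continuity in the level, there is
\[
m'\in[m-A_0,\ m+M+A_0]
\]
such that $\Block_K$ has probability exactly $1-\delta_0$ for $G-m'$. Set $m_{k+1}=m'/\sigma$. Then (P) gives (a).

\smallskip
\emph{Connectors.} By the choice of $A_1$, $\Block_K$ fails for $F-(m'+A_1)$ with probability at least $\delta_0/2$. If $k\ge2$, apply Lemma \ref{l:conn} in generation $k-1$. It gives points $y_i$ such that each $x\in\Z^d$ has, with probability at least $1-b^{-c}$, a \emph{connector}: a connected subset of $\{F\le m'+A_1+2\}\cap B_{2K}(x)$ meeting every $B_1(x+y_i)$. If $k=1$, this holds for any such points, by (b) with $M_*$. Put $L=\lceil b^\kappa\rceil$ with $\kappa=\min\{1/4,c/(2d)\}$. With probability $1-o(1)$, all $x\in B_{6L}$ have connectors.

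\smallskip
\emph{Proof of (b).} In the present units, the given function satisfies $[h]\le b^{-1/2}$ and $h\le-m'-\sigma M\le-m'-M+1$. By (P), it suffices to prove that $\Link_L$ has probability $1-o(1)$ for $G+h$.

On $\Low(y)$ we have $\phi+h\le-m-M$ on $B_6(y)$. So with probability $1-o(1)$, $\Link_1(y)$ holds at every $y\in B_{6L}$ where $\Low(y)$ does. Call $X\in K\Z^d$ good if $\phi\le A_1$ on $B_{4K}(X)$, and for each $x\in\Z^d\cap B_K(X)$ some $\Low(x+y_i)$ occurs. This is a decreasing event of probability at least $1-\delta_0$.

If $X$ is good, the connectors of all $x\in B_K(X)$ are open, by the choice of $M$. The connectors of neighbouring points $x,x'$ both meet every $B_2(x+y_i)$, so they are joined by a local giant. Hence the connectors along any connected set of good sites lie in one open cluster.

Let $E_y$ be the event that $\Low(y)$ occurs and that the site of $K\Z^d$ nearest to $y$ is joined to distance $\rho/2$ by good sites. By the FKG inequality and Lemma \ref{l:peierls}, $\P[E_y]\ge p/2$. Apply Lemma \ref{l:capture} with $\mathcal U=\Z^d$. With probability $1-o(1)$, each point of $B_{2L}$ connected to $B_{4L}^c$ is joined inside $B_{4L}$ to the local giant of some $y$ at which $E_y$ occurs. This giant meets the connector of $y$. By Lemma \ref{l:peierls}, with probability $1-o(1)$ all these connectors lie in one component of $B_{6L}$, which meets $B_L$ and $B_{5L}^c$. This is $\Link_L$.

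\smallskip
\emph{Proof of (c).} Now we only know that $[h]\le b^{-1/2}$. Call $x\in L\Z^d$ good if at most $(5L)^d$ open components of $B_{3L}(x)$ meet both $B_L(x)$ and $B_{2L+2}(x)^c$. We claim that this has probability $1-o(1)$. If $h\ge-m'$ on $B_{6L}(x)$, this follows from (P). Otherwise $h\le-m'+1$ there, and we apply Lemma \ref{l:capture} with $\mathcal U=\Z^d$ and $E_y=\{\phi\le-A_0-M-1\text{ on }B_6(y)\}$. With probability $1-o(1)$, each of the components then contains the local giant of some $y\in B_{2L+2}(x)$, which proves the claim.

By Lemma \ref{l:peierls}, except with probability $Ce^{-cb/L}$, every path from $B_b$ to $B_{2b}^c$ meets $B_L(x)$ for a good $x$. There are then at most $Cb^d$ components to count. \qed

\subsection{Two consequences}

\begin{corollary}\label{c:fine}
Let $\lambda,\delta>0$, and let $\eps$ be a negative power of $b$. There are $M'$ and $k_0$, depending on $b,\lambda,\delta,\eps$, such that for $k\ge k_0$ and $S\subset B_b$ the following holds on an event of probability at least $1-\delta$ that depends only on the noise in $S^2$. There is a set $\mathcal O$ with
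\[
\{F_k\le m_k+\lambda\}\subset\mathcal O\subset\{F_k\le m_k+M'\}\quad\text{on }S^1,
\]
such that at every point of $\eps\Z^d\cap S$, $\Link_\eps$ holds for $\mathcal O$ and $\Block_\eps$ holds for $\{F_k\le m_k-M'\}$.
\end{corollary}
\begin{proof}
Fix $j$ large. With probability $1-\delta/2$, the fields $F_k-m_k$ and $\sigma^{-j}(F_{k-j}(b^j\cdot)-m_{k-j})$ differ on $S^1$ by at most some $C'=C'(b,j,\delta)$. Take $\mathcal O=\{F_{k-j}(b^j\cdot)\le m_{k-j}+M+\lambda+C'\}$. By (a), (b) and (P), the remaining probability of failure is at most $C(b/\eps)^de^{-c\eps b^j}\le\delta/2$.
\end{proof}

\begin{corollary}\label{c:crit}
We have $|\ell_c-\sigma^km_k|\le C_\alpha\sigma^k$, and $\{f\le\ell_c\}$ does not percolate. For every quad, $\limsup_nP_n(\cQ,\lambda)$ is less than $1$ and tends to $0$ as $\lambda\to-\infty$. For proper quads, $\liminf_nP_n(\cQ,\lambda)$ is positive and tends to $1$ as $\lambda\to\infty$. These bounds are uniform over mixed models.
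\end{corollary}
\begin{proof}
The sequence $\sigma^km_k$ converges at the stated rate to some $\ell_\infty$. Define $P_n$ with $\ell_\infty$ for the moment. Since
\begin{equation}\label{e:scale}
P_n(b\cQ,\lambda)=P_{n+1}(\cQ,\lambda/\sigma),
\end{equation}
we may assume $D\subset B_1$. In generation $n$ the field is $F_n+Y$, where $Y$ is independent of $F_n$ and its law does not depend on $n$. On $B_b$, with positive probability, $Y$ lies above any given constant, and likewise below. The bounds on $P_n$ now follow from Corollary \ref{c:fine}. In particular, annulus crossing probabilities at $\ell_\infty$ stay away from $1$, so by ergodicity $\{f\le\ell_\infty\}$ does not percolate.

Let $\ell>\ell_\infty$. In the original units, let $\mathcal O_n$ be the set where the sum of the generations below $\lfloor n/2\rfloor$ is at most $\ell-1/n$. By (b), (P) and Borel--Cantelli, almost surely for large $n$ it satisfies $\Link_{b^n}$ on $b^n\Z^d\cap B_{b^{n+2}}$. By Gaussian tail bounds, $\mathcal O_n\subset\mathcal O_{n+1}\subset\{f\le\ell\}$ on $B_{b^{n+3}}$ for large $n$. The local giants thus form an unbounded component. Hence $\ell_c=\ell_\infty$.
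\end{proof}

\section{The number of pivotal boxes}\label{s:piv}

Let $v=f+U$ with $U$ smooth and deterministic. A \emph{connection event} $E$ is the event that $A_1$ and $A_2$ are joined by an open path in a bounded set $V$. In generation $k$ we write
\[
v=F_k+\phi_k+H_k .
\]
A box is \emph{pivotal} if $E$ holds when the box is contracted to one open point, and fails when it is deleted. This depends only on the field outside the box, and is inherited by larger boxes. Let $\Piv_i(x)$ be the event that, in generation $i$, the box $B_2(x)$ is pivotal.

Work in generation $i$ and write $h_i=\phi_i+H_i$. The \emph{shell} of $x$ is the set of lattice points at distance between $19$ and $21$ from $x$. Generation $i$ is \emph{regular} at $x$ if:
\begin{enumerate}
\item[(R1)] $[h_i]_{B_{30}(x)}\le\sqrt b$ and $|W_i(B_{31}(x))|\le\sqrt b$;
\item[(R2)] $\Block_1$ holds on the shell for $F_i-m_i$; and for $t\in\{0,100\sqrt b\}$, if $h_i-t\le-m_i-M$ on $B_{30}(x)$, then $\Link_1$ holds on the shell for $v-t$.
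\end{enumerate}
Suppose that $B_{40}(x)\subset V\setminus(A_1\cup A_2)$, that generation $i$ is regular, and that $\Piv_i(x)$ holds. Then the shell is crossed by two arms that are not connected outside $B_2(x)$. By (R2), neither $h_i\ge-m_i$ nor $h_i\le-m_i-M$ can hold throughout $B_{30}(x)$. So by (R1),
\begin{equation}\label{e:local}
-M-60\sqrt b\le h_i+m_i\le60\sqrt b\quad\text{on }B_{30}(x).
\end{equation}

\begin{lemma}\label{l:reg}
Let $1\le i_0<i_1$ and $j=i_1-i_0$. Working in generation $i_1$, let $g(x)=[h_{i_1}]_{B_1(x)}$, and condition on the generations $\ge i_1$ and on all noise outside $B_1(x)$. The probability that at least $j/100$ generations in $[i_0,i_1)$ are irregular at $x$ is at most $e^{2g(x)/b}b^{-100dj}$.
\end{lemma}
\begin{proof}
Passing to the next finer generation divides $[\,\cdot\,]$ by at least $b$. So the sum over $i$ of the quantities in (R1) is at most $2g(x)/b+\sum_iY_i$, where the variables $Y_i=2[\phi_i]_{B_{30}(x)}+|W_i(B_{31}(x))|$ are independent with $\E e^{Y_i}\le C$. Hence (R1) fails $j/200$ times with probability at most $\exp(2g(x)/b+Cj-j\sqrt b/200)$.

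Now condition on the generations $\ge i$ and on the noise outside $B_{40}(x)$, in the units of generation $i$. This determines the regularity of all higher generations. By Proposition \ref{p:window}, the conditional probability that (R1) holds and (R2) fails is at most $Ce^{-\sqrt b}$. So this happens $j/200$ times with probability at most $2^j(Ce^{-\sqrt b})^{j/200}$.
\end{proof}

\begin{lemma}\label{l:count}
In the original units, let $X\subset b^{i_0}\Z^d$, and suppose that $X^+=X+B_{b^{i_1}}$ lies in $V\setminus(A_1\cup A_2)$. Let $\partial$ be the derivative along a shift that lowers $v$ by a function at least $\id_{X^+}$. Then
\[
\sum_{x\in X}\P[\Piv_{i_0}(x)]\le C_b\,\sigma^{i_0}\,\partial\P[E]+b^{-100dj}\sum_{x\in X}\E e^{2g(x)/b}.
\]
The same holds conditionally on noise that is not shifted and is either of generation $\ge i_1$ or outside $X^+$.
\end{lemma}
\begin{proof}
Decompose according to the first regular generation $i\in[i_0,i_1)$. By Lemma \ref{l:reg}, the case that there is none gives the last term. Let $\mathcal E_i(x)$ be the event that $i$ is regular and $\Piv_i(x)$ holds. It is determined by the conditioning in Lemma \ref{l:reg} with $i$ in place of $i_1$. So generation $i$ contributes at most $2b^{-100d(i-i_0)}\P[\mathcal E_i(x)]$.

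Work in generation $i$, and let $\beta_x=\bar q\star\id_{B_{31}(x)}$. On $\mathcal E_i(x)$, (R2) and \eqref{e:local} show that $E$ holds for $v-100\sqrt b\,\beta_x$ and fails for $v+100\sqrt b\,\beta_x$. Given the noise orthogonal to $\theta=W_i(B_{31}(x))$, the event $E$ is a half-line in $\theta$. On $\mathcal E_i(x)$ its endpoint is at most $C\sqrt b$ in absolute value, so the density of $\theta$ there is at least $1/C_b$. Therefore
\[
\P[\mathcal E_i(x)]\le C_b\,\partial_{\id_{B_{31}(x)}}\P[E].
\]
The sum of these shifts over $x\in X$ lowers $v$ by at most $C\sigma^ib^{d(i-i_0)}\id_{X^+}$. Use the linearity and monotonicity of the derivative, and sum over $i$.
\end{proof}

\section{Renewal at a single scale}\label{s:renewal}

In the original units, a \emph{microcell} is a cube $y+[0,b)^d$ with $y\in b\Z^d$. Let $\omega_y$ be the noise of generations $0$ and $1$ in it. The event $\Piv_1(y)$ is independent of $\omega_y$, and outside it $E$ does not depend on $\omega_y$. For $\zeta\in L^2$ and a union $S$ of microcells, put
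\[
Z(S)=\sum_{y\in S}\id_{\Piv_1(y)},\qquad Z_\zeta(S)=\sum_{y\in S}\id_{\Piv_1(y)}\,\id_E\,\zeta(\omega_y).
\]

A \emph{$k$-cube} is a box $Q$ of side $b^{k+1}$ centred in $b\Z^d$. We work in generation $k$, with the origin at its centre, and set
\[
Q_j=B_{b/2-100j},\qquad Q_*=B_{11\rho}.
\]
We call $Q_*$ the \emph{core}. Let $\cG(S)$ be generated by the generations $>k$ and all noise outside $S$. Suppose, as \eqref{e:rep} will allow, that $H_k+m_k=q\star a_k$ with $a_k$ determined by the generations $>k$. The cube is \emph{tame} if $Q\subset V\setminus(A_1\cup A_2)$ and $|a_k|\le b^2$ on $B_b$.

In a tame cube, let $X$ be a set of lattice points of generation $i$ at distance at least $r_0$ from the sets being connected and from the complement of the domain. Apply Lemma \ref{l:count} with $b^{i_1-k}\le\min(r_0,1)$ and a shift of $W_k$. This gives
\begin{equation}\label{e:count}
\sum_{x\in X}\P[\Piv_i(x)\,|\,\cG(S)]\le C(b,r_0)\,\sigma^{i-k},
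\end{equation}
provided that $i<i_1$ and $X^3\subset S\subset Q$.

\begin{proposition}\label{p:renewal}
For every $\delta>0$ there are $c>0$ and $k_0$, depending on $b$ and $\delta$, such that the following holds for $k\ge k_0$. To each connection event and $k$-cube one can associate an event $\Good\in\cG(Q_4)$ with these properties.
\begin{enumerate}
\item[(i)] If $Q$ is tame, then $\P[Q_3\text{ is pivotal},\ \Good^c\,|\,\cG(Q)]\le\delta$.
\item[(ii)] Take two independent copies of the model, with events $E,E'$ and $k$-cubes $Q,Q'$. There is a random variable $w\in[0,1]$, not depending on the noise of generations $<k$ in the two cores, such that conditionally on $\cG(Q)$ and $\cG'(Q')$, for all $\zeta,\tilde\zeta\in L^2$,
\begin{align}
\E[w\,Z_\zeta(Q_*)Z'_{\tilde\zeta}(Q'_*)]&=\E[w\,Z_{\tilde\zeta}(Q_*)Z'_\zeta(Q'_*)],\label{e:sym}\\
\E[w\,Z(Q_*)Z'(Q'_*)]&\ge c\,\E[\id_{\Good}\id_{\Good'}Z(Q_5)Z'(Q'_5)].\label{e:doeb}
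\end{align}
\end{enumerate}
\end{proposition}

\begin{proof}
For a cube that is not tame, take $\Good=\emptyset$ and $w=0$. Otherwise condition on $\cG(Q)$ throughout. In this proof constants may depend on $b$ and $\delta$, and $k$ is so large that all the scales used exceed the length of an edge.

\smallskip
\emph{Step 1: separation of arms.} In this step connections are taken in $V\setminus Q_3$. Let $r_1$ be a small negative power of $b$. By \eqref{e:count} and $\sigma\ge b^{-1/2}$, the expected number of $x\in r_1\Z^d\cap(Q_1\setminus Q_2)$ with $B_{10r_1}(x)$ pivotal is at most $Cr_1^{-1/2}$. So for small $r_1$ there is a boundary $\partial B_{t_1}\subset Q_1\setminus Q_2$, with $t_1\in r_1\Z$, that contains such an $x$ with probability at most $\delta/4$.

For each $x\in r_1\Z^d\cap\partial B_{t_1}$, repeat this with $A_1\cup B_{5r_1}(x)$ in place of $A_1$ and a much smaller $r$ in place of $r_1$, counting only points at distance at least $8r_1$ from $x$. We find $t\in r\Z\cap[t_1,t_1+r_1]$ such that, except with probability $\delta/4$, no such pivotal box is centred on $\partial B_t$, for any $x$.

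For $x_1,x_2\in r\Z^d\cap\partial B_t$ with $|x_1-x_2|\ge r_1$, let $\Sep(x_1,x_2)$ be the event that
\begin{itemize}
\item $A_i$ is connected to $B_r(x_i)$ outside $B_t$, for $i=1,2$;
\item $A_1\cup B_{4r}(x_1)$ is not connected to $A_2\cup B_{4r}(x_2)$ in $V\setminus Q_3$.
\end{itemize}
Suppose that $Q_3$ is pivotal and neither exceptional event occurs. Follow an arm from each $A_i$ until it first reaches $B_t$, to find $x_i$. Choose $x$ as above within $2r_1$ of $x_1$. The box $B_{10r_1}(x)$ is reached from $A_1$ and is not pivotal, so it is not reached from $A_2$. Thus $|x_2-x|\ge9r_1$. In the same way, $B_{10r}(x_2)$ is not reached from $A_1\cup B_{5r_1}(x)$. Hence $\Sep(x_1,x_2)$ holds.

\smallskip
\emph{Step 2: the standard neck.} Let $R=\lfloor b/100\rfloor$, and let $\mathcal Z$ be the set of points within distance $12$ of the axis $\R e_1$. For $s\in[0,2\rho]$ define
\[
h^s=-m+A_0-(A_0+M+\rho)\,\bar q\star\id_{\mathcal Z}+s\,\bar q\star\id_{B_{10\rho}} .
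\]
The following hold with probability $1-o(1)$.
\begin{enumerate}
\item[(N1)] On $B_{2R}$ we have $|\phi|\le\rho$.
\item[(N2)] $\Link_1$ holds for $F-(m+M)$ at the integer points of the axis in $B_{2R}$.
\item[(N3)] $\{F+\phi\le m-A_0\}\cap B_{2R}$ contains no path of diameter $\rho$.
\end{enumerate}
The local giants in (N2) at the points $je_1$, $R/4\le j\le3R/4$, form a connected set $\mathcal M_1$, which is open for $F+\phi+h^s$. Define $\mathcal M_2$ likewise on the negative axis. We call $B_{12\rho}$ the \emph{hole}. With probability $1-o(1)$ we also have:
\begin{enumerate}
\item[(N4)] For $F+\phi+h^0$, every open crossing of $B_{3R/4}\setminus B_{R/4}$ is connected to $\mathcal M_1\cup\mathcal M_2$ inside $B_R$ and outside the hole.
\end{enumerate}
Indeed, apply Lemma \ref{l:capture} at the points of $\partial B_{\lfloor R/2\rfloor}$, with $L=\lfloor R/5\rfloor$. Take for $\mathcal U$ the sites within distance $20$ of the axis, and $E_y=\{\phi\le-A_0-M\text{ on }B_{30}(y)\}$. The second alternative is excluded by (N3). In the first, (b) gives $\Link_1$ on $\Z^d\cap B_{20}(y)$, which joins the crossing to $\mathcal M_1\cup\mathcal M_2$.

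Let $E^s$ be the event that $\mathcal M_1$ and $\mathcal M_2$ are connected in $B_R$ for $F+\phi+h^s$. By (N1)--(N3),
\begin{equation}\label{e:ends}
\P[E^0]=1-o(1),\qquad\P[E^{2\rho}]=o(1).
\end{equation}
From now on we require (N1)--(N4) only as far as they concern points outside the hole.

\smallskip
\emph{Step 3: attaching the arms to the neck.} For each of the finitely many pairs $(x_1,x_2)$, choose disjoint compact sets $T_1,T_2$ as follows. The set $T_i$ is the union of $B_{2r}(x_i)$, of the box $B_{10}(\pm(R+10)e_1)$ on the side of $\mathcal M_i$, and of a curve joining them in $B_{t-r}\setminus B_{R+10}$. Let $\eps=b^{-j}$ be less than $r/100$ and than every $\operatorname{dist}(T_1,T_2)/100$. Put $T=T_1\cup T_2$, $\bar q_\eps=\eps^{-d}\bar q(\cdot/\eps)$, and
\[
u=M''\,\bar q_\eps\star\big[(\id_{B_{t-\eps}\setminus T^{12\eps}}-\id_{T^{12\eps}})\,\id_{B_{R+\eps}^c}\big].
\]
Define a shift $\tau$ of the noise, in two parts. First, write $h^s+m=q\star a^s$ and add $(a^s-a_k)\id_{B_{R+3}}$ to $W_k$. This replaces $H_k$ by $h^s$ on $B_{R+2}$, changes nothing outside $B_{R+4}$, and is bounded in between. Second, add $u$ to the field by shifting $W_{k-j}$ outside $B_R$. The shift $\tau$ is supported in $Q$ and has bounded norm.

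Let $\Fail$ be the event that one of the following does not hold for the unshifted noise:
\begin{itemize}
\item (N1)--(N4);
\item $|\phi|\le\lambda_1$ on $B_{b/2-10}$;
\item the conclusion of Corollary \ref{c:fine} for $S=B_{b/2-50}\setminus B_R$, with $\lambda\ge M$ so large that, when $|\phi|\le\lambda_1$, the open points of $S^1$ lie in $\mathcal O$;
\item for all $(x_1,x_2)$ and $s$, the pairing of the noise with $\tau$ is at most $\lambda_2$ in absolute value.
\end{itemize}
We choose $\lambda_1$, then $\lambda$ and $M'$, then $M''$, then $\lambda_2$. We can make the last three items fail with total probability at most $\delta/400$, since $\tau$ is affine in $s$. We take $M''$ so large that, outside $\Fail$ and after the shift, $\mathcal O$ is open where $u=-M''$, and open points where $u=M''$ lie in $\{F\le m-M'\}$.

\begin{claim}\label{c:neck}
On $\Sep(x_1,x_2)\setminus\Fail$, the event $E$ holds for the shifted noise if and only if $E^s$ holds for the unshifted noise. This remains true after any modification of the configuration in the hole.
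\end{claim}
\begin{proof}
The shifted field equals $F+\phi+h^s$ on $B_R$. We first check that $\mathcal M_i$ is connected to $A_i$ outside the hole. The arm from $A_i$ to $B_r(x_i)$ stays open, since $u\le0$ outside $B_t$. Near $x_i$ it lies in $\mathcal O$, so it meets the chain of local giants of $\mathcal O$ along $T_i\setminus B_{R+1}$. This chain is open, since $u=-M''$ on it. The giants in (N2) extend $\mathcal M_i$ along the axis to $\pm(R+10)e_1$. They are open, and outside $B_R$ they lie in $\mathcal O\cap T_i$, so they meet the same chain.

Next let $T_i^+=T_i^{13\eps}$. We show that no open path outside the hole joins $A_1\cup T_1^+$ to $A_2\cup T_2^+$. Take a minimal such path, so that its interior avoids $T_1^+\cup T_2^+$. Off these sets, $u\ge0$ everywhere and $u=M''$ on $B_{t-2\eps}\setminus B_{R+2\eps}$. So the path has no piece of diameter $5\eps$ in that annulus, and it lies either outside $B_{t-8\eps}$ or inside $B_{R+1}$. In the first case its interior was open before the shift, and joins $A_1\cup B_{4r}(x_1)$ to $A_2\cup B_{4r}(x_2)$, contradicting $\Sep$. In the second case it crosses the hyperplane $e_1^\perp$ outside the hole, contradicting (N3).

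So $E^s$ implies $E$, and $\mathcal M_1,\mathcal M_2$ are not connected outside the hole. Conversely, cut an open path from $A_1$ to $A_2$ at its visits to the hole, and consider the pieces that leave $B_R$. By (N4), each is connected outside the hole to exactly one $\mathcal M_i$, and its ends at the hole are connected to this $\mathcal M_i$ inside $B_R$. The first piece has label $1$ and the last has label $2$. Two consecutive pieces thus have different labels, and between them the path stays in $B_R$. Hence $E^s$ holds.
\end{proof}

Let $\Good(x_1,x_2)=\Sep(x_1,x_2)\cap\{\P[\Fail|\cG(Q_4)]\le1/100\}$, and let $\Good$ be the union of these events. The events (N1)--(N4) are independent of $\cG(Q_4)$ and fail with probability at most $1/200$. So Markov's inequality and Step 1 give (i).

\smallskip
\emph{Step 4: the weight.} Fix the pair that maximises $\pi=\P[\Good(x_1,x_2)]$. By \eqref{e:count} with $S=Q_4$,
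\begin{equation}\label{e:upper}
\E[\id_{\Good}Z(Q_5)]\le C\sigma^{-k}\pi .
\end{equation}
We may assume $\pi>0$. Let $\mathcal R=\Good(x_1,x_2)\setminus\Fail$. Split the noise of generations $\le k$ in $B_{R+1}$ into $\omega_*$, the noise of generations $<k$ in the core, and the rest, $I$. Then $\omega_*$ is independent of $(\mathcal R,I)$, and $I$ is independent of $\cG(Q_4)$. Put $\gamma(I)=\P[\mathcal R|I]$ and $\mathcal S=\{\gamma\ge\pi/2\}$. Since
\[
\pi\big(\P[\mathcal S^c]-1/100\big)\le\P[\mathcal R\cap\mathcal S^c]\le\pi\,\P[\mathcal S^c]/2,
\]
we have $\P[\mathcal S]\ge49/50$. Do the same for the second copy. After translation, $\mathcal S$ and $\mathcal S'$ are sets of values of the same variable $I$, and $\mathcal S^*=\mathcal S\cap\mathcal S'$ has probability at least $24/25$. None of these sets depends on $s$.

Let $Z^s,Z^s_\zeta$ denote $Z(Q_*),Z_\zeta(Q_*)$ for the event $E^s$. These are functions of $(I,\omega_*)$. Decreasing $s$ by $t'$ lowers the field by less than does shifting $W_1$ by $C\sigma^kt'$ on the core, and that shift does not affect $I$. So $s\mapsto\P[\mathcal S^*\cap E^s]$ is Lipschitz, with derivative at most $C\sigma^k\E[\id_{\mathcal S^*}Z^s]$ in absolute value. By \eqref{e:ends} we can fix $s$, common to both copies, with
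\begin{equation}\label{e:lower}
\E[\id_{\mathcal S^*}Z^s]\ge c\sigma^{-k}.
\end{equation}

By the Cameron--Martin formula, $\E[\Psi(\omega)]=\E[\Psi(\tau\omega)J(\omega)]$ for all $\Psi$, with a density $J$ that is at least some $c_1>0$ on $\mathcal R$. Define $w_1\in[0,1]$ by
\[
w_1(\tau\omega)=\frac{c_1\pi}{2J(\omega)\gamma(I)}\,\id_{\mathcal R}(\omega)\,\id_{\mathcal S^*}(I).
\]
It does not depend on $\omega_*$. The shift leaves $\omega_*$ unchanged, so Claim \ref{c:neck} gives
\[
\E[w_1Z_\zeta(Q_*)]=\tfrac12c_1\pi\,\E[\id_{\mathcal S^*}Z^s_\zeta],\qquad \E[w_1Z(Q_*)]=\tfrac12c_1\pi\,\E[\id_{\mathcal S^*}Z^s].
\]
The expectations on the right are the same for both copies. So $w=w_1w_1'$ satisfies \eqref{e:sym}, and \eqref{e:doeb} follows from \eqref{e:upper} and \eqref{e:lower}.
\end{proof}

\section{A ratio limit theorem for pivotal points}\label{s:ratio}

We first soften the boundary of a quad, to remove pivotal points near it. Let $D\subset B_{1/2}$ and $|\ell|\le n$. Put $n_1=n-\lceil n/(10d)\rceil$ and $r_n=b^{n_1}$, and suppose that $b^n\operatorname{dist}(A,A')\ge20r_n$. Consider the function equal to $-n^2$ within $4r_n$ of $b^n(A\cup A')$, to $n^2$ at the points of $B_{2b^n}$ further than $6r_n$ from $b^nD$, and to $0$ elsewhere. Let $U_n$ be its convolution with $r_n^{-d}\bar q(\cdot/r_n)$. The \emph{soft crossing} $E_n(\cQ,\ell)$ is the connection event with
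\[
v=f+U_n-\ell,\qquad V=B_{b^n},\qquad A_1=(b^nA)^{r_n},\qquad A_2=(b^nA')^{r_n}.
\]
For large $n$, except with probability $e^{-n^2}$, we have $|f|<n^2/2$ at all retained points of $B_{2b^n}$. On this event:
\begin{enumerate}
\item[(S1)] a crossing of $b^n\cQ$ by $\{f\le\ell\}$ implies $E_n(\cQ,\ell)$, which implies a crossing of $(b^n\cQ)^{7r_n}$;
\item[(S2)] no microcell within $r_n$ of $A_1\cup A_2\cup V^c$ is pivotal, since the retained points near it are all open or all closed.
\end{enumerate}

For $\zeta\in L^2$ with mean zero, define
\[
D_\zeta(E)=\sum_y\E[\id_E\,\zeta(\omega_y)]=\E[Z_\zeta(\R^d)].
\]
The derivative in $\ell$ is $D_{\zeta_0}$, where $\zeta_0$ is the mass of $W_1$ in the microcell times $-1/(\sigma\int q)$.

\begin{theorem}[Ratio limit theorem]\label{t:ratio}
There are $\alpha_0,\eta>0$, depending only on $d,q,\Lambda,b$, such that the following holds for $\alpha<\alpha_0$. For every mixed model and every mean-zero $\zeta$ there is a number $c(\zeta)$, with $|c(\zeta)|\le C\|\zeta\|_2$, such that every soft crossing $E$ at scale $n\ge n_0$ satisfies
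\[
|D_\zeta(E)-c(\zeta)D_{\zeta_0}(E)|\le C\|\zeta\|_2\,b^{-\eta n}.
\]
Here $C$ and $n_0$ may depend on $\alpha$ and $b$.
\end{theorem}
\begin{proof}
Take two independent copies of the model, with soft crossings $E$ at scale $n$ and $E'$ at scale $n$ or $n+1$. We use the generations $k\in[k_1,k_2)$, where $k_1=\lceil n/4\rceil$ and $k_2=\lfloor n/2\rfloor$. There are $J\ge n/5$ of them.

By \eqref{e:rep}, $H_k+m_k=q\star a_k$, where $a_k$ is the sum of a constant, of $\sum_{j\ge1}\sigma^j(p_j\star W_{k+j})(\cdot/b^j)$, and of a term coming from $U_n$. The first two derivatives of this last term are at most
\[
C\sigma^{-k}b^{k-n_1}n^2b^{d(n-n_1)/2}\le b^{-n/4}.
\]
Apply Lemma \ref{l:count} with $i_0=1$, $i_1=k_2$ and a shift of $W_n$. Together with (S2), it gives
\begin{equation}\label{e:mass}
\E[Z(\R^d)]\le C\sigma^{-n},
\end{equation}
and likewise for $E'$.

In each copy, take nested partitions of $\R^d$ into $k$-cubes, translated by an independent element of $b\Z^d$ that is uniform modulo the largest cubes. For a random function $\Psi$ of two microcells, put
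\[
\langle\Psi\rangle=\E\sum_{y,y'}\id_{\Piv_1(y)}\id_{\Piv_1'(y')}\Psi(y,y').
\]
Apply Proposition \ref{p:renewal} with $\delta=b^{-10^5d}$. Let $Q,Q'$ be the $k$-cubes containing $y,y'$. Let $w_k(y,y')$ be their weight if $y\in Q_*$ and $y'\in Q'_*$, and zero otherwise. Call $k$ \emph{good for $y$} if $y\in Q_5$ and $\Good$ occurs. Define
\[
\Theta_k=\prod_{k\le i<k_2}(1-w_i),\qquad g_k=\#\{i\in[k,k_2):\ i\text{ is good for $y$ and for $y'$}\}.
\]
The boxes $Q_*$ and $Q_5$ are unions of cubes of the lower generations. So $\Theta_{k+1}$ and $g_{k+1}$ depend on $y,y'$ only through $Q,Q'$, and are measurable with respect to $\cG(Q)$ and $\cG'(Q')$. This has two consequences.

First, let $\Delta=\id_E\id_{E'}\big(\zeta(\omega_y)\zeta_0(\omega'_{y'})-\zeta_0(\omega_y)\zeta(\omega'_{y'})\big)$. By \eqref{e:sym}, $\langle\Theta_{k+1}w_k\Delta\rangle=0$ for each $k$, and so $\langle\Delta\rangle=\langle\Theta_{k_1}\Delta\rangle$. Since $\omega_y$ is independent of $\Piv_1(y)$, the Cauchy--Schwarz inequality gives
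\begin{equation}\label{e:cs}
|\langle\Delta\rangle|\le C\|\zeta\|_2\,\langle1\rangle^{1/2}\langle\Theta_{k_1}\rangle^{1/2}.
\end{equation}
Second, \eqref{e:doeb} gives $\langle(1+c)^{g_k}\Theta_k\rangle\le\langle(1+c)^{g_{k+1}}\Theta_{k+1}\rangle$. Hence
\begin{equation}\label{e:theta}
\langle\Theta_{k_1}\rangle\le(1+c)^{-J/2}\langle1\rangle+\langle\id_{g_{k_1}<J/2}\rangle .
\end{equation}

It remains to show that most generations are good for a pivotal microcell $y$. By (S2) we may assume that $y$ is at distance at least $r_n$ from $A_1\cup A_2\cup V^c$. If $k$ is not good for $y$, then one of the following occurs:
\begin{enumerate}
\item $y\notin Q_5$;
\item generation $k$ is irregular at $y$;
\item $|\phi_k(y)|+\sup_{B_{2b}(y)}\|\nabla a_k\|_1>\sqrt b$;
\item $y\in Q_5$, $Q$ is tame, $Q_3$ is pivotal, and $\Good$ fails.
\end{enumerate}
Indeed, if (2) and (3) fail, then \eqref{e:local} shows that $Q$ is tame. We bound the probability that each occurs for at least $J/100$ values of $k$.

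The events (1) are independent of each other and of the field, and have probability at most $C/b$. This gives the bound $e^{-J}$. For (2), Lemma \ref{l:reg} gives $Cb^{-100dJ}$. For (3), the sum over $k$ of the left side has exponential moment at most $C^J$, as in the proof of Lemma \ref{l:reg}, and we obtain the same bound. Each event (4) has probability at most $\delta$ given $\cG(Q)$, which determines the events (4) of higher generations. This gives $2^J\delta^{J/100}\le b^{-100dJ}$.

There are at most $Cb^{dn}$ microcells. So by \eqref{e:mass}, the last term of \eqref{e:theta} is at most $Ce^{-J}\sigma^{-2n}$. With \eqref{e:cs}, we conclude that
\begin{equation}\label{e:det}
|D_\zeta(E)D_{\zeta_0}(E')-D_{\zeta_0}(E)D_\zeta(E')|=|\langle\Delta\rangle|\le C\|\zeta\|_2\,\sigma^{-2n}b^{-2\eta n},
\end{equation}
where $\eta\in(0,1/(20d))$ \emph{does not depend on $\alpha$}. Now choose $\alpha_0$ so that $\sigma^{-3}\le b^\eta$ and $\sigma\ge1-1/M$.

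Fix a proper quad. By Corollary \ref{c:crit}, (S1) and the mean value theorem, for each large $n$ there is a level at which its soft crossing $E'_n$ has $D_{\zeta_0}(E'_n)\ge1$. By \eqref{e:det}, the ratios $D_\zeta(E'_n)/D_{\zeta_0}(E'_n)$ converge to some $c(\zeta)$, with error at most $C\|\zeta\|_2\sigma^{-2n}b^{-2\eta n}$. Taking $n=n_0$ bounds $c(\zeta)$. Finally, apply \eqref{e:det} with $E'=E'_n$, and use $D_{\zeta_0}(E)\le C\sigma^{-n}$.
\end{proof}

\section{Proof of the main results}\label{s:final}

\begin{proof}[Proof of Theorem \ref{t:gen}]
\emph{Comparison.} Join an admissible model to the reference model through the mixed models with $(s,s')=(\min\{1,2-t\},\min\{1,t\})$, for $t\in[0,2]$. Let $\Psi_n(t,\ell)$ be the probability of $E_n(\cQ,\ell)$. Differentiating the law of the retention variables gives $\partial_t\Psi_n=D_{\zeta_t}$, where $\zeta_t$ is their score in one microcell. A Bernoulli$(s)$ variable has a score of norm $(s(1-s))^{-1/2}$, so $\int_0^2\|\zeta_t\|_2\,dt<\infty$.

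Let $c_t$ be the number $c(\zeta_t)$ of the model at time $t$. By Theorem \ref{t:ratio}, $|\partial_t\Psi_n-c_t\,\partial_\ell\Psi_n|\le C\|\zeta_t\|_2b^{-\eta n}$. Put $\theta=\int_0^2c_t\,dt$. Integrating along $t\mapsto(t,\ell-\int_0^tc_u\,du)$ gives
\begin{equation}\label{e:flow}
|\Psi_n(0,\ell)-\Psi_n(2,\ell-\theta)|\le Cb^{-\eta n},
\end{equation}
uniformly over quads and bounded $\ell$. For a proper quad, Corollary \ref{c:crit} and (S1) show that $\Psi_n$ tends to $0$ below the critical level and to $1$ above it. So $\theta$ is the difference of the two critical levels. Apply \eqref{e:flow} to each of two admissible models, and use (S1). Since $7r_nb^{-n}\le\eps_n$ for large $n$, this proves \eqref{e:comp}.

\smallskip
\emph{Convergence.} The field $\sigma^{-1}\psi(b\,\cdot)$ has the law of $\phi_0+\psi$. So rescaling the reference model by one generation gives the model $\Gamma=b^{-1}\Z^d$, $\xi=\phi_0$, which is admissible. Its crossing probability $P'_n(\cQ,\lambda)$ is the probability $P_{n+1}(\cQ,\lambda)$ of the reference model. By \eqref{e:comp},
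\[
P_n(\cQ,\lambda)\le P_{n+1}(\cQ^{\eps_n},\lambda)+C\eps_n
\]
for that model and all large $n$. The $\eps_n$ are summable. Hence, for $D\subset B_{1/4}$ and small $\eps<\eps'$,
\[
\limsup_{n\to\infty}P_n(\cQ^\eps,\lambda)\le\liminf_{n\to\infty}P_n(\cQ^{\eps'},\lambda).
\]
This proves \eqref{e:main} for the reference model, and \eqref{e:comp} transfers it, with the same $\Pi$, to every admissible model. The identity \eqref{e:scale} extends it to all quads and gives property (2).

\smallskip
\emph{The remaining properties.} The admissible model $\phi_0+\psi$ on $\R^d$ is invariant in law under Euclidean isometries, and the limits in \eqref{e:main} do not depend on the norm used to thicken $\cQ$. This gives (1). Property (3), the finiteness of $\ell_c$ and the absence of percolation at $\ell_c$ follow from Corollary \ref{c:crit}.
\end{proof}

\begin{thebibliography}{BKKKL92}

\bibitem[AG91]{ag} M.~Aizenman and G.~Grimmett. Strict monotonicity for critical points in percolation and ferromagnetic models. \emph{J. Stat. Phys.}, 63:817--835, 1991.

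\bibitem[BKKKL92]{bkkkl} J.~Bourgain, J.~Kahn, G.~Kalai, Y.~Katznelson and N.~Linial. The influence of variables in product spaces. \emph{Israel J. Math.}, 77:55--64, 1992.

\bibitem[BR06]{br} B.~Bollob\'as and O.~Riordan. The critical probability for random Voronoi percolation in the plane is $1/2$. \emph{Probab. Theory Related Fields}, 136:417--468, 2006.

\bibitem[CD26]{cd} Z.~Cai and J.~Ding. Scaling limit of critical loop soup clusters in three, four, and five dimensions. arXiv:2609.08702.

\bibitem[CDPR24]{cdpr} C.~Chalhoub, A.~Drewitz, A.~Pr\'evost and P.-F.~Rodriguez. Universality classes for percolation models with long-range correlations. arXiv:2403.18787.

\bibitem[CMN26]{cmn} A.~Chiarini, S.~Muirhead and M.~Nitzschner. Minimal surfaces and disconnection in strongly correlated percolation models. arXiv:2612.04062.

\bibitem[DGRS23]{dgrs} H.~Duminil-Copin, S.~Goswami, P.-F.~Rodriguez and F.~Severo. Equality of critical parameters for percolation of Gaussian free field level sets. \emph{Duke Math. J.}, 172:839--913, 2023.

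\bibitem[DM21]{dm} V.~Dewan and S.~Muirhead. Upper bounds on the one-arm exponent for dependent percolation models. arXiv:2102.12123.

\bibitem[DPR23]{dpr} A.~Drewitz, A.~Pr\'evost and P.-F.~Rodriguez. Critical exponents for a percolation model on transient graphs. \emph{Invent. Math.}, 232:229--299, 2023.

\bibitem[GLZ26]{glz} H.~Guo, X.~Li and Y.~Zeng. Quasi-multiplicativity and scaling relations in three-dimensional critical percolation. arXiv:2612.50439.

\bibitem[GM90]{gm} G.~Grimmett and J.~Marstrand. The supercritical phase of percolation is well behaved. \emph{Proc. R. Soc. Lond. A}, 430:439--457, 1990.

\bibitem[GM21]{gwm} E.~Gwynne and J.~Miller. Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \emph{Invent. Math.}, 223:213--333, 2021.

\bibitem[GPS13]{gps13} C.~Garban, G.~Pete and O.~Schramm. Pivotal, cluster, and interface measures for critical planar percolation. \emph{J. Amer. Math. Soc.}, 26:939--1024, 2013.

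\bibitem[GPS18]{gps18} C.~Garban, G.~Pete and O.~Schramm. The scaling limits of near-critical and dynamical percolation. \emph{J. Eur. Math. Soc.}, 20:1195--1268, 2018.

\bibitem[Kes86]{k86} H.~Kesten. The incipient infinite cluster in two-dimensional percolation. \emph{Probab. Theory Related Fields}, 73:369--394, 1986.

\bibitem[Kes87]{k87} H.~Kesten. Scaling relations for 2D-percolation. \emph{Comm. Math. Phys.}, 109:109--156, 1987.

\bibitem[LPS94]{lps} R.~Langlands, P.~Pouliot and Y.~Saint-Aubin. Conformal invariance in two-dimensional percolation. \emph{Bull. Amer. Math. Soc.}, 30:1--61, 1994.

\bibitem[MS22]{ms} S.~Muirhead and F.~Severo. Percolation of strongly correlated Gaussian fields I. Decay of subcritical connection probabilities. arXiv:2206.10723.

\bibitem[Mui22]{m24} S.~Muirhead. Percolation of strongly correlated Gaussian fields II. Sharpness of the phase transition. arXiv:2206.10724.

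\bibitem[OS07]{os} R.~O'Donnell and R.~Servedio. Learning monotone decision trees in polynomial time. \emph{SIAM J. Comput.}, 37:827--844, 2007.

\bibitem[Pit82]{pitt} L.~Pitt. Positively correlated normal variables are associated. \emph{Ann. Probab.}, 10:496--499, 1982.

\bibitem[Smi01]{smi} S.~Smirnov. Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits. \emph{C. R. Acad. Sci. Paris}, 333:239--244, 2001.

\bibitem[Tim13]{timar} \'A.~Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.}, 141:475--480, 2013.

\bibitem[Wei84]{w84} A.~Weinrib. Long-range correlated percolation. \emph{Phys. Rev. B}, 29:387, 1984.

\end{thebibliography}
\end{document}
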